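\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\pat}{\partial_t}
\newcommand{\pax}{\partial_x}
\newcommand{\PV}{\mathrm{P.V.}\!}
\newcommand{\LL}{\mathcal L}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}

\title{Global regularity for the confined Muskat problem\\ up to slope $\sqrt3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the stable Muskat problem in a strip has a global Lipschitz solution for every initial interface with slope at most $\sqrt3$. No condition on the amplitude or the depth is needed, and the slope decays at an explicit rate. If the interface starts at a positive distance from the walls, the solution is classical for positive times, and it is unique for $C^{1,\gamma}$ data. The constant $\sqrt3$ is optimal for the maximum principle, and periodic interfaces touching a wall do lose regularity. For infinite depth the sharp constant is $2.98\ldots$, and we obtain global classical solutions below it. The constant previously known in that case was $1$.
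\end{abstract}

\section{Introduction}
Two immiscible, incompressible fluids of equal viscosity fill the porous strip $\RR\times(-l,l)$, whose walls are impermeable. In suitable units their velocity obeys Darcy's law
$$
u=-\nabla P-(0,\rho),\qquad \nabla\cdot u=0 .
$$
The density equals $\rho^1$ above the graph of a function $f(x,t)$ and $\rho^2$ below it. We always work in the stable regime $\rho^2>\rho^1$. Our aim is to find the range of slopes in which the interface cannot steepen, whatever its distance to the walls, and to solve the problem globally in that range.

Without walls the interface satisfies (see \cite{CG07})
\begin{equation}\label{plane}
\pat f=\frac{\rho^2-\rho^1}{2\pi}\PV\int_\RR\frac{(\pax f(x)-\pax f(x-\eta))\,\eta}{\eta^2+(f(x)-f(x-\eta))^2}\,d\eta .
\end{equation}
C\'ordoba and Gancedo \cite{CG09} proved a maximum principle for slopes smaller than $1$, and global Lipschitz solutions were built on it in \cite{CCGS}. Monotone data were treated in \cite{DLL}, and a uniformly continuous slope was shown to prevent singularities in \cite{CGSV}. Cameron \cite{Cam} obtained global classical solutions when $(\sup\pax f_0)(\sup(-\pax f_0))<1$. They are unique for $C^{1,\gamma}$ data, and a localized form of this condition gives local solutions \cite{CCHNX}. To our knowledge, Cameron's is the weakest known condition on the size of the slope alone that ensures global existence. Larger slopes are allowed if the $\dot H^{3/2}$ seminorm is small \cite{CL,AN}, but some restriction is necessary, because steep waves can turn over \cite{CCFGL}.

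In the strip the equation is $\pat f=\frac{\rho^2-\rho^1}{2\pi}\pax\Psi[f]$, where (see \cite{CGO})
\begin{multline}\label{strip}
\Psi[f](x)=\PV\int_\RR\bigg[\arctan\frac{\tan\big(\frac{\pi}{4l}(f(x)-f(x-\eta))\big)}{\tanh\frac{\pi\eta}{4l}}\\
+\arctan\Big(\tan\big(\tfrac{\pi}{4l}(f(x)+f(x-\eta))\big)\tanh\tfrac{\pi\eta}{4l}\Big)\bigg]d\eta .
\end{multline}
We refer to this equation as \eqref{strip}. C\'ordoba, Granero-Belinch\'on and Orive \cite{CGO} proved a maximum principle for the slope under the conditions
$$
\|\pax f_0\|_{L^\infty}<1,\qquad \tan\frac{\pi\|f_0\|_{L^\infty}}{2l}<\|\pax f_0\|_{L^\infty}\tanh\frac{\pi}{4l},
$$
and a third inequality between amplitude, slope and depth. For a second family of small data they showed that the slope stays below $1$. Granero-Belinch\'on \cite{G} constructed global Lipschitz weak solutions for both families. The walls can help a wave to turn \cite{GG}. More recently, Zlato\v s developed a local theory that allows contact with the boundary \cite{Z1}. On the half-plane he proved a maximum principle for slopes at most $3/10$, with no condition on the height, and deduced that interfaces touching the bottom can become singular in finite time \cite{Z2}.

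Our main result removes every condition on the amplitude and the depth. Weak and classical solutions are understood as in Definition \ref{def}.

\begin{teo}\label{main}
Let $f_0\in W^{1,\infty}(\RR)$ take values in $[-l,l]$, and assume that
$$
B_0:=\|\pax f_0\|_{L^\infty}\le\sqrt3 .
$$
Then \eqref{strip} has a global weak solution such that
\begin{equation}\label{bounds}
\|f(t)\|_{L^\infty}\le\|f_0\|_{L^\infty},\qquad
\|\pax f(t)\|_{L^\infty}\le B_0\Big(1+\frac{\rho^2-\rho^1}{6l}B_0^2\,t\Big)^{-1/2}.
\end{equation}
If $\|f_0\|_{L^\infty}<l$, this solution is classical, and it belongs to $L^\infty([\delta,\infty),C^{2,\beta}(\RR))$ for some $\beta>0$ and all $\delta>0$. If in addition $f_0\in C^{1,\gamma}(\RR)$ for some $\gamma>0$, it is the only classical solution.
\end{teo}

The slope estimate fails beyond $\sqrt3$, and regularity fails at the walls.

\begin{teo}\label{sharp}
\begin{enumerate}
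\item For every $B>\sqrt3$ there is $f_0\in C_c^\infty(\RR)$ with $\|f_0\|_{L^\infty}<l$ and $\|\pax f_0\|_{L^\infty}=B$ such that the solution of \eqref{strip} has $\|\pax f(t)\|_{L^\infty}>B$ for all small $t>0$.
\item Let $f_0\in H^3_{loc}(\RR)$ be periodic and nonconstant, with $\|f_0\|_{L^\infty}=l$ and $\|\pax f_0\|_{L^\infty}\le\sqrt3$. Then the $H^3_{loc}$ solution of \eqref{strip} has a finite lifespan, although its slope never exceeds $\sqrt3$.
\end{enumerate}
\end{teo}

The regularity in Theorem \ref{main} rests on a new estimate for \eqref{plane}, which also improves the known theory in infinite depth. For $q>0$ set
\begin{equation}\label{L}
\LL(q)=\cot\phi+\frac{\cos^2(\phi/2)}{\sin^3\phi},\qquad \phi=\frac23\arctan q .
\end{equation}
This function decreases continuously from $+\infty$ to $\sqrt3$. We call a pair $a,b>0$ \emph{admissible} if $a<\LL(b)$ and $b<\LL(a)$.

\begin{teo}\label{deep}
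Let $(a,b)$ be admissible, and let $f_0\in W^{1,\infty}(\RR)$ satisfy $-a\le\pax f_0\le b$. Then \eqref{plane} has a global classical solution with $\|f(t)\|_{L^\infty}\le\|f_0\|_{L^\infty}$ and $-a\le\pax f\le b$. The $C^{2,\beta}$ bound and the uniqueness statement of Theorem \ref{main} hold for it. If instead $a>\LL(b)$, there is $f_0\in C_c^\infty(\RR)$ with $-a\le\pax f_0\le b$ and $\max_x\pax f(x,t)>b$ for all small $t>0$.
\end{teo}

These results compare with the earlier ones as follows.
\begin{enumerate}
\item Theorem \ref{main} covers all the data in \cite{G}. That paper asks whether a wave of small slope can steepen because it is close to the walls, and whether small Lipschitz data can develop corners. For interfaces at a positive distance from the walls, both answers are negative up to slope $\sqrt3$.
\item Since $\LL(q)>\cot\phi>1/q$, every pair with $ab<1$ is admissible, so Theorem \ref{deep} covers the data of \cite{Cam}. It also covers $\|\pax f_0\|_{L^\infty}<B_*$, where $B_*=2.98\ldots$ is the fixed point of $\LL$. Since $\LL(1)=4+3\sqrt3$, it covers $-1\le\pax f_0\le9$ as well.
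\item The walls lower the threshold of the maximum principle from $B_*$ to $\sqrt3$, and this value does not depend on the depth.
\end{enumerate}
Two questions are not settled here. The constants $\sqrt3$ and $B_*$ are sharp for the maximum principle, but we do not claim that slightly steeper waves turn over. Nor do we prove uniqueness for general Lipschitz data (see Remark \ref{remuniq}) or for weak solutions touching the walls.

In Section \ref{sec2} we prove the maximum principles for smooth periodic solutions, and in Section \ref{sec3} we show that these solutions are global. General data are reached by approximation in Section \ref{sec4}. Section \ref{sec5} deals with uniqueness and Section \ref{sec6} with optimality.

\begin{rem}
After rescaling we may assume that $l=\pi/2$ and $\rho^2-\rho^1=2\pi$. The new time variable is $(\rho^2-\rho^1)t/4l$. We often omit $t$, and we write $v=\pax f$ and $\Lambda=(-\pax^2)^{1/2}$. H\"older norms include the supremum norm. Both equations are invariant under $f\mapsto-f$.
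\end{rem}

\section{The periodic problem}\label{sec2}
\subsection{Strategy and local solutions}
We leave the equation unchanged and approximate the datum by smooth periodic functions, whose extrema are attained. At a maximum of the slope, its time derivative is an integral along the graph. In \cite{CG09} the integrand is required to have a sign, and this gives the constant $1$. We treat the integral as a functional to be maximized over Lipschitz graphs, as in \cite{Z2}. We then add suitable exact derivatives to the integrand, that is, calibrations in the sense of the calculus of variations.

The local theory is due to Zlato\v s. Let $\|f\|_{\tilde H^3}=\sup_x\|f\|_{H^3(x-1,x+1)}$.

\begin{prop}[{\cite[Section 1]{Z1}}]\label{local}
Let $\|f_0\|_{\tilde H^3}<\infty$, and in the case of the strip let $|f_0|\le\pi/2$. Then \eqref{plane}, respectively \eqref{strip}, has a unique solution on a maximal interval $[0,T^*)$ such that $\|f(t)\|_{\tilde H^3}+\|\pat f(t)\|_{W^{1,\infty}}$ is locally bounded. Moreover, $\sup f$ is nonincreasing and $\inf f$ is nondecreasing. In the strip, $\|f_0\|_{L^\infty}=\pi/2$ implies $\|f(t)\|_{L^\infty}=\pi/2$ for all $t<T^*$. If $T^*<\infty$, then $\int_0^{T^*}\|\pax f\|^4_{C^{1,\beta}}dt=\infty$ for every $\beta\in(0,1]$.
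\end{prop}

We call these \emph{local solutions}. They lie in $C([0,T^*),C^{2,1/4})$ by Sobolev embedding and interpolation. By uniqueness, they are periodic if $f_0$ is.

\subsection{The equation for the slope}
For fixed $x$ and $h\ne0$ we write
$$
q=v(x),\qquad p=v(x+h),\qquad d=\frac{f(x+h)-f(x)}h,\qquad \tau=1+iq .
$$
Since $\partial_hd=(p-d)/h$, every Lipschitz function $\chi$ satisfies
\begin{equation}\label{null}
\partial_h\frac{\chi(d)}h=\frac{(p-d)\chi'(d)-\chi(d)}{h^2}\quad\text{for a.e. }h .
\end{equation}
We also define
$$
g_q(s)=\partial_s\frac{(s-q)^2}{1+s^2}=\frac{2(s-q)(1+qs)}{(1+s^2)^2},\qquad \kappa(q,s)=\partial_s\frac{s-q}{1+s^2}.
$$
The following formulas for infinite depth are known \cite{CG09,Cam}.

\begin{lem}\label{lemplane}
Equation \eqref{plane} reads
$$
\pat f=N[f]:=\PV\int\frac{d-q}{1+d^2}\frac{dh}h .
$$
For $f\in C^{2,1/4}$ we have $\pax N[f]=V\pax v+J$, where
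$$
V=-\PV\int\frac{dh}{h(1+d^2)},\qquad J=\PV\int\kappa(q,d)\frac{p-q}{h^2}\,dh=\PV\int g_q(d)\frac{dh}{h^2}.
$$
\end{lem}
\begin{proof}
With $h=-\eta$, the integrands of \eqref{plane} and $N$ differ by $\partial_h\arctan d$, whose integral is zero. Differentiation with $h$ fixed gives the first form of $J$. This is legitimate because the differentiated integrand is $O(|h|^{-3/4})$ near $0$, and is integrable at infinity once $h$ is paired with $-h$. The second form follows from \eqref{null} with $\chi(s)=(s-q)/(1+s^2)$, since $\chi(d)/h$ has the same limit at $0^+$ and $0^-$.
\end{proof}

For the strip we use complex notation. Put
$$
Z(\zeta)=\frac12\coth\frac\zeta2,\qquad S(\zeta)=-Z'(\zeta)=\frac1{4\sinh^2(\zeta/2)},
$$
$$
\zeta_1=h+i(f(x+h)-f(x)),\qquad \zeta_2=h-i(\pi+f(x+h)+f(x)),\qquad p_1=p,\quad p_2=-p .
$$
Thus $\zeta_1$ follows the interface and $\zeta_2$ follows its reflection in a wall. We have $\partial_h\zeta_j=1+ip_j$ and $\pax\zeta_j=i(p_j-q)$. For $w\in\mathbb C$ and $m\in\RR$,
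\begin{equation}\label{alg}
\Im[w\,\partial_h\zeta_j]=\Im[w(1+im)]+(p_j-m)\Re w .
\end{equation}

\begin{lem}\label{lemstrip}
Let $f$ be a local solution of \eqref{strip}. On the set where $|f|<\pi/2$, the function $\pat v$ is continuous and
\begin{equation}\label{ft}
\pat f=-2f-\sum_{j=1,2}\PV\int\Im[\tau Z(\zeta_j)]\,dh .
\end{equation}
At the points of this set where $\pax v=0$ we have
\begin{equation}\label{vt}
\pat v=-4q-\sum_{j=1,2}\int\Im[\tau^2S(\zeta_j)]\,dh,
\end{equation}
and, as $\delta\to0$,
\begin{equation}\label{exact}
\sum_{j=1,2}\int_{|h|>\delta}S(\zeta_j)\,\partial_h\zeta_j\,dh=-2+\frac2{\tau\delta}+o(1).
\end{equation}
\end{lem}
\begin{proof}
Since $\Re Z(h+ir)=\frac{\sinh h}{2(\cosh h-\cos r)}$, carrying out the derivative in \eqref{strip} gives
\begin{equation}\label{ft0}
\pat f=\sum_j\PV\int(p_j-q)\Re Z(\zeta_j)\,dh .
\end{equation}
Apply \eqref{alg} with $w=Z(\zeta_j)$ and $m=q$. The sum $\sum_j\Im[Z(\zeta_j)\partial_h\zeta_j]=\sum_j\partial_h\arg\sinh(\zeta_j/2)$ is the $h$-derivative of
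$$
\arctan\frac{\tan\frac{f(x+h)-f(x)}2}{\tanh\frac h2}-\arctan\Big(\tan\frac{f(x+h)+f(x)}2\tanh\frac h2\Big).
$$
This function is continuous at $h=0$ and tends to $\mp f(x)$ as $h\to\pm\infty$. This proves \eqref{ft}. Differentiating as in Lemma \ref{lemplane}, we obtain the continuous expression
$$
\pat v=-2q+\sum_j\PV\int\Big((p_j-q)\Re[\tau S(\zeta_j)]-\pax v(x)\Re Z(\zeta_j)\Big)dh .
$$
Now let $\pax v(x)=0$, so that $\zeta_1=\tau h+O(|h|^{9/4})$. The $j$-th integral in \eqref{exact} equals $-1+Z(\zeta_j(\delta))-Z(\zeta_j(-\delta))$. Since $Z(\zeta)=1/\zeta+O(\zeta)$ and $\zeta_2(0)$ is not a pole of $Z$, we get \eqref{exact}. Finally, \eqref{alg} with $w=\tau S(\zeta_j)$ and $m=q$, together with \eqref{exact}, gives \eqref{vt}.
\end{proof}

Away from the walls, the two equations differ by lower order terms. Let
$$
Y(h,r,s)=Z(h+i(s-r))-\frac1{h+i(s-r)}+Z(h-i(\pi+r+s)).
$$
The function $Y(h,0,0)$ is odd in $h$. For $|r|,|s|\le M<\pi/2$, the difference $Y(h,r,s)-Y(h,0,0)$ and its derivatives in $(r,s)$ are $O((1+h^2)^{-1})$. Also, $N[f]=-\PV\int\Im[\tau/\zeta_1]\,dh$. Hence, if $\|f\|_{L^\infty}\le M$, then \eqref{ft} becomes
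\begin{equation}\label{split}
\pat f=N[f]-2f-\Im(\tau U[f]),\qquad U[f](x)=\int\big(Y(h,f(x),f(x+h))-Y(h,0,0)\big)dh .
\end{equation}
Therefore
\begin{equation}\label{eqv}
\pat v=(V-\Re U)\,\pax v+J+e,\qquad e=-2v-\Im(\tau\,\pax U).
\end{equation}
For $0<\epsilon<1$, and with constants depending on $M$ and on the bound for the slopes,
\begin{equation}\label{lot}
\|U\|_{W^{1,\infty}}+\|e\|_{L^\infty}\le C,\quad \|e\|_{C^\epsilon}\le C(1+\|v\|_{C^\epsilon}),\quad \|U[f]-U[\tilde f]\|_{L^\infty}\le C\|f-\tilde f\|_{L^\infty}.
\end{equation}
In the plane, \eqref{eqv} holds with $U=e=0$.

\subsection{Maximum principle for $\pax f$ in the strip}
The constant $\sqrt3$ comes from the next lemma.

\begin{lem}\label{key}
Let $0\le B\le\sqrt3$ and $\tau=1+iB$. For all real $r$ and $h\ne0$,
$$
\Re\big[\tau^3S(h+ir)\big]\le\frac1{4\sinh^2(h/2)}+\frac{|\tau|^3-1}{4\cosh^2(h/2)} .
$$
\end{lem}
\begin{proof}
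Expanding both sides shows that, for real $s$,
\begin{equation}\label{poly}
1-\Re\frac{\tau^3}{(1+is)^2}=\frac{(s-B)^2\big((s+B)^2+3-B^2\big)}{(1+s^2)^2}\ge0 .
\end{equation}
If $e^{i\vartheta}=\frac{1-is}{1+is}$, then $e^{i\vartheta}(1+\cos\vartheta)=2(1+is)^{-2}$. Hence $(1+\cos\vartheta)\Re(\tau^3e^{i\vartheta})\le2$ for every $\vartheta$.

Let $c=\cosh h$ and $W=\coth\frac{h+ir}2$. Since $|W+1|=e^h|W-1|$, the point $W$ lies on a circle, namely $W=(c+e^{i\vartheta})/\sinh h$ for some $\vartheta$. Thus
$$
S(h+ir)=\frac{W^2-1}4=\frac{e^{i\vartheta}(c+\cos\vartheta)}{2(c^2-1)} .
$$
Writing $c+\cos\vartheta=(1+\cos\vartheta)+(c-1)$, we conclude that
$$
\Re[\tau^3S]\le\frac{2+(c-1)|\tau|^3}{2(c^2-1)}=\frac1{2(c-1)}+\frac{|\tau|^3-1}{2(c+1)} .\qedhere
$$
\end{proof}

\begin{prop}\label{MPstrip}
Let $f$ be a periodic local solution of \eqref{strip}, possibly touching the walls, with $B_0=\|\pax f_0\|_{L^\infty}\le\sqrt3$. Then, for $t<T^*$,
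$$
\|\pax f(t)\|_{L^\infty}\le B_0\big(1+\tfrac23B_0^2t\big)^{-1/2}.
$$
\end{prop}
\begin{proof}
Let $B=B(t)=\max_x|v(x,t)|$.

\textbf{Step 1 (a point of maximal slope):} Suppose that $v(x)=B\in(0,\sqrt3]$. Then $\pax v(x)=0$. Also $|f(x)|<\pi/2$, because the slope vanishes at contact points. Let $\sigma=\tau^2/\bar\tau=\tau^3/(1+B^2)$. By \eqref{alg} with $w=\sigma S(\zeta_j)$ and $m=-B$,
$$
-\Im[\tau^2S(\zeta_j)]=(p_j+B)\Re[\sigma S(\zeta_j)]-\Im[\sigma S(\zeta_j)\,\partial_h\zeta_j].
$$
The weights $p_j+B$ are nonnegative, and their sum is $2B$. By Lemma \ref{key},
$$
\sum_j\int_{|h|>\delta}(p_j+B)\Re[\sigma S(\zeta_j)]\,dh\le\frac{2B}{1+B^2}\Big(\frac2\delta-1+|\tau|^3-1\Big)+o(1).
$$
By \eqref{exact},
$$
-\sum_j\int_{|h|>\delta}\Im[\sigma S(\zeta_j)\,\partial_h\zeta_j]\,dh=\frac{2B}{1+B^2}\Big(3-B^2-\frac2\delta\Big)+o(1).
$$
The singular terms cancel, and \eqref{vt} gives
$$
\pat v(x)\le\frac{2B}{1+B^2}\big((1+B^2)^{3/2}-1-3B^2\big).
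$$
By convexity, $(1+B^2)^{3/2}\le1+\frac73B^2$ for $0\le B^2\le3$. Therefore
$$
\pat v(x)\le-\frac{4B^3}{3(1+B^2)}\le-\frac{B^3}3 .
$$

\textbf{Step 2 (integration in time):} Points where $v=-B$ are handled by symmetry. When $B>0$, the function $\pat v$ is continuous near the points where $|v|=B$. So the right derivative of $B(t)$ is the maximum of $\sgn(v)\pat v$ over these points, and it is at most $-B^3/3$ whenever $0<B\le\sqrt3$. Thus $B$ cannot cross the level $\sqrt3$, and the estimate follows by integration.
\end{proof}

\begin{rem}
On the half-plane, \eqref{vt} holds with $\zeta^{-2}$ in place of $S(\zeta)$ and without the term $-4q$. The computation of Step 1, using only \eqref{poly}, then gives $\pat v\le0$ at a point of maximal slope $B\le\sqrt3$. This should be compared with the bound $3/10$ in \cite{Z2}.
\end{rem}

\subsection{Maximum principle for $\pax f$ in the plane}
We first describe $g_q$ for $q=\tan\theta>0$. Let $\phi=2\theta/3$. For $s=\tan\psi$,
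$$
g_q(s)=\frac{\cos^2\psi\,\sin(2\psi-2\theta)}{\cos^2\theta},\qquad \partial_\psi\big[g_q(\tan\psi)\big]=\frac{2\cos\psi\cos(3\psi-2\theta)}{\cos^2\theta}.
$$
So $g_q$ is positive on $(-\infty,-1/q)$ and negative on $(-1/q,q)$. It increases up to $s_*=-\cot\phi$, where it equals $g_*=\sin^3\phi/\cos^2\theta$, and it decreases on $[s_*,-1/q]$. Moreover,
$$
\int_{s_*}^qg_q=-\frac{(s_*-q)^2}{1+s_*^2}=-\frac{\cos^2(\phi/2)}{\cos^2\theta}.
$$
By \eqref{L}, for every $L$,
\begin{equation}\label{balance}
(L+s_*)g_*+\int_{s_*}^qg_q=g_*\,(L-\LL(q)).
\end{equation}

The factor $g_q(s)/(s-q)$ changes sign when $1+qs$ does. Nevertheless, $J$ lies between two uniformly elliptic expressions.

\begin{lem}\label{elliptic}
Let $(a,b)$ be admissible. There is $\lambda=\lambda(a,b)\in(0,1)$ with the following property. If $f\in C^{2,1/4}$ and $-a\le v\le b$, then for each $x$ there are measurable functions $K^\pm(h)$ such that
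$$
\lambda\le K^\pm\le\frac1\lambda,\qquad\Big|K^\pm-\frac2{1+q^2}\Big|\le\frac{|d-q|}\lambda,
$$
and
$$
\PV\int K^-\,\frac{d-q}{h^2}\,dh\le J(x)\le\PV\int K^+\,\frac{d-q}{h^2}\,dh .
$$
\end{lem}
\begin{proof}
It suffices to find $K^+$. The lower bound then follows by considering $-f$ and the pair $(b,a)$.

\textbf{Step 1 (calibrations):} Let $L\ge a$. Let $\chi$ be Lipschitz, piecewise $C^1$ and nonincreasing on $[-L,\infty)$, and suppose that it vanishes on $[s_1,\infty)$ for some $s_1<q$. Put $F(s)=\partial_s((L+s)\chi(s))$, using right derivatives. Since $p\ge-L$ and $\chi'\le0$, \eqref{null} gives
$$
\partial_h\frac{\chi(d)}h\le-\frac{F(d)}{h^2}.
$$
The function $\chi(d)/h$ vanishes near $h=0$ and tends to zero at infinity. Hence $\int F(d)h^{-2}dh\le0$, and
\begin{equation}\label{JF}
J(x)\le\PV\int(g_q-F)(d)\,\frac{dh}{h^2}.
\end{equation}
We claim that there is $c=c(a,b)>0$ such that we can arrange
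\begin{equation}\label{claim}
g_q(s)-F(s)\le-c(q-s)\ \text{ on }[-a,q],\qquad F=0\ \text{ on }[q-c,\infty),\qquad|F|\le1/c .
\end{equation}
Given this, let $K^+=(g_q-F)(d)/(d-q)$ if $d<q$, and $K^+=\max\{2(1+qd)(1+d^2)^{-2},\lambda\}$ if $d\ge q$. For small $\lambda$ this function has all the required properties.

\textbf{Step 2 (the positive part of $g_q$):} If $q\le1/(2a)$, then $1+qs\ge1/2$ on $[-a,q]$, and $F=0$ satisfies \eqref{claim}. So let $1/(2a)\le q\le b$, and put $L=\max\{a,-s_*\}$. We have $L<\LL(q)$, because $a<\LL(b)\le\LL(q)$ and $\cot\phi<\LL(q)$. Define
$$
\hat g(s)=g_q(\max\{s,s_*\})\ge g_q(s),\qquad X(s)=\int_{-L}^s\hat g .
$$
Then $X(-1/q)>0$, the function $X$ is strictly decreasing on $[-1/q,q]$, and $X(q)<0$ by \eqref{balance}. So $X$ has a unique zero $s_0\in(-1/q,q)$, which depends continuously on $q$.

Let $\chi_0(s)=X(s)/(L+s)$ for $s<s_0$, and $\chi_0(s)=0$ for $s\ge s_0$. On $[-L,-1/q]$ this is the running mean of the nonincreasing function $\hat g$. On $[-1/q,s_0]$ its numerator is nonnegative and decreasing. So $\chi_0$ is nonincreasing. The corresponding function in Step 1 is $F_0=\hat g\,\mathbf 1_{s<s_0}$.

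\textbf{Step 3 (a strict margin):} Let $s_1=(s_0+q)/2$. Let $\chi_1$ equal $1$ for $s\le s_0$ and $0$ for $s\ge s_1$, and be affine in between. Then $F_1=1$ for $s<s_0$, and $F_1=0$ for $s\ge s_1$. By compactness, $q-s_0$ and $1+qs_0$ are bounded below by positive constants, uniformly in $q\in[1/(2a),b]$. Hence $|F_1|\le C$, and $g_q(s)\le-c_1(q-s)$ on $[s_0,q]$ for some $c_1(a,b)>0$.

Take $\chi=\chi_0+\mu\chi_1$ with $\mu=\mu(a,b)>0$ small. Then $g_q-F\le-\mu$ on $[-L,s_0)$, and $g_q-F\le g_q/2$ on $[s_0,q]$. This proves \eqref{claim}.
\end{proof}

\begin{prop}\label{MPplane}
Let $(a,b)$ be admissible, and let $f$ be a periodic local solution of \eqref{plane} with $-a\le\pax f_0\le b$. Then $-a\le\pax f\le b$ for $t<T^*$.
\end{prop}
\begin{proof}
The pair $(a+\delta,b+\delta)$ is admissible for small $\delta>0$. As long as $-a-\delta\le v\le b+\delta$, Lemma \ref{elliptic} gives $\pat v=J\le0$ at each maximum of $v$, since $d\le q$ there. Likewise $\pat v\ge0$ at each minimum. Thus $\max v$ is nonincreasing and $\min v$ is nondecreasing, and a continuity argument finishes the proof.
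\end{proof}

\section{Global existence for periodic data}\label{sec3}
Throughout this section $f$ is a periodic local solution of either equation with $\|f_0\|_{L^\infty}\le M$ and $-a\le\pax f_0\le b$, where $(a,b)$ is admissible. In the strip we assume that $M<\pi/2$ and $a=b=\sqrt3$. This pair is admissible because $\LL>\sqrt3$. By Propositions \ref{local}--\ref{MPplane} these bounds persist. No constant below depends on the period.

We use the modulus of continuity method of Kiselev, Nazarov and Volberg \cite{KNV}. Cameron \cite{Cam} adapted it to \eqref{plane}, and we follow him in using a time-dependent scale and in the estimate \eqref{drift}. Lemma \ref{elliptic} takes the place of his positive kernel. For $0<\epsilon\le1/4$ let
$$
\omega_\epsilon(\xi)=\epsilon\xi^\epsilon\ \text{ for }0\le\xi\le1,\qquad\omega_\epsilon(\xi)=\epsilon+\epsilon\log(1+\epsilon\log\xi)\ \text{ for }\xi\ge1 .
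$$
This function is increasing, concave, unbounded, and $C^1$ on $(0,\infty)$. For every $r>0$, the function $\omega=\omega_\epsilon(\cdot/r)$ satisfies
\begin{equation}\label{omega}
\xi\omega'(\xi)\le\epsilon\min\{\omega(\xi),1\},\qquad\xi\omega'(\xi)\int_0^\xi\frac{\omega(h)}h\,dh\le\epsilon\,\omega(\xi).
\end{equation}
Indeed, take $r=1$. For $\xi\le1$ both inequalities are immediate. For $\xi\ge1$ we have $\xi\omega'=\epsilon^2/(1+\epsilon\log\xi)$, and the integral is at most $1+\omega\log\xi\le\omega\,(1+\epsilon\log\xi)/\epsilon$. The first inequality in \eqref{omega} implies that $\omega(\xi)/\xi^\epsilon$ is nonincreasing.

Suppose that $v$ has some increasing modulus of continuity $\omega$. Let $\xi=|x_1-x_2|$, and write $q_i,d_i$ for the values of $q,d$ at $x_i$. Then
\begin{equation}\label{dd}
|d_i-q_i|\le\omega(|h|),\qquad|d_1-d_2|=\Big|\frac1h\int_{x_2}^{x_1}\big(v(y+h)-v(y)\big)dy\Big|\le\frac{\xi\,\omega(|h|)}{|h|}.
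\end{equation}
In the integral defining $V(x_i)$ we may subtract the odd function $1/(h(1+q_i^2))$ on $|h|<\xi$. This gives
\begin{equation}\label{drift}
|V(x_1)-V(x_2)|\le4\int_0^\xi\frac{\omega(h)}h\,dh+2\xi\int_\xi^\infty\frac{\omega(h)}{h^2}\,dh .
\end{equation}

\begin{lem}\label{twopoint}
There is $\epsilon_0(a,b)\in(0,1/4]$ such that the following holds for $\epsilon\le\epsilon_0$ and $r>0$. Suppose that $v$ has the modulus $\omega=\omega_\epsilon(\cdot/r)$, and that $v(x_1)-v(x_2)=\omega(\xi)$ with $\xi=|x_1-x_2|>0$. Then $\pax v(x_1)=\pax v(x_2)=\pm\omega'(\xi)$, and
$$
\pax N[f](x_1)-\pax N[f](x_2)\le-\frac\lambda2\,\frac{\omega(\xi)}\xi .
$$
\end{lem}
\begin{proof}
Here $C$ depends only on $a$ and $b$. Let $m=\sgn(x_1-x_2)\,\omega'(\xi)$. We have
$$
v(x_1+s)-q_1\le\omega(|x_1+s-x_2|)-\omega(\xi),\qquad v(x_2+s)-q_2\ge\omega(\xi)-\omega(|x_1-x_2-s|).
$$
Hence $\pax v(x_i)=m$. By \eqref{drift} and \eqref{omega}, the transport term $m(V(x_1)-V(x_2))$ is at most $C\epsilon\,\omega(\xi)/\xi$.

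To bound $J(x_1)-J(x_2)$, we use $K^+$ at $x_1$ and $K^-$ at $x_2$. For $|h|\le\xi$, the concavity of $\omega$ and averaging in $s$ give $d_1-q_1\le mh/2\le d_2-q_2$. Therefore
$$
\PV\int_{|h|<\xi}K^+\frac{d_1-q_1}{h^2}\,dh\le\frac m2\int_{|h|<\xi}\Big(K^+-\frac2{1+q_1^2}\Big)\frac{dh}h\le\frac{\omega'(\xi)}\lambda\int_0^\xi\frac{\omega(h)}h\,dh\le\frac\epsilon\lambda\frac{\omega(\xi)}\xi .
$$
The contribution of $|h|<\xi$ to $-J(x_2)$ obeys the same bound.

For $|h|>\xi$, both $d_1-q_1$ and $q_2-d_2$ are at most
$$
E(h):=\omega(\xi)\big((1+|h|/\xi)^\epsilon-1\big),\qquad\text{and}\qquad\int_{|h|>\xi}\frac{E(h)}{h^2}\,dh\le C\epsilon\frac{\omega(\xi)}\xi .
$$
Since $\lambda\le K^\pm\le1/\lambda$,
$$
K^+(d_1-q_1)+K^-(q_2-d_2)\le\lambda\big(d_1-d_2-\omega(\xi)\big)+\frac2\lambda E(h).
$$
By \eqref{dd}, $|d_1-d_2|\le\omega(\xi)(\xi/|h|)^{1/2}$ in this region. Thus
$$
\int_{|h|>\xi}\frac{d_1-d_2-\omega(\xi)}{h^2}\,dh\le\frac{2\omega(\xi)}\xi\int_1^\infty\frac{s^{-1/2}-1}{s^2}\,ds=-\frac23\frac{\omega(\xi)}\xi .
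$$
The sum of all the terms is at most $(-\frac23\lambda+C\epsilon)\,\omega(\xi)/\xi$.
\end{proof}

From now on we fix $\epsilon\le\epsilon_0$, and constants may depend on $a,b,M$ and $\epsilon$.

\begin{lem}\label{holder}
For $0<t<T^*$ we have $\|v(t)\|_{C^\epsilon}\le C(1+t^{-\epsilon})$. Moreover, $\sup_t\|v(t)\|_{C^\epsilon}$ is bounded in terms of $\|\pax f_0\|_{C^\epsilon}$.
\end{lem}
\begin{proof}
Define $\Xi$ by $\omega_\epsilon(\Xi)=a+b$. Put $\nu=\lambda/(4\Xi)$ and $r(t)=\min\{r_0,r_1+\nu t\}$, where $0<r_1\le r_0$ and $r_0$ is fixed below. We claim that
\begin{equation}\label{mod}
|v(x,t)-v(y,t)|<\omega_\epsilon\big(|x-y|/r(t)\big)\qquad\text{for }x\ne y .
\end{equation}
We have $\omega_\epsilon(s)\ge(a+b)(s/\Xi)^\epsilon$ for $s\le\Xi$, and $\omega_\epsilon(s)>a+b$ for $s>\Xi$. So \eqref{mod} holds at $t=0$ if $r_1$ is small in terms of $r_0$ and $\|\pax f_0\|_{C^\epsilon}$.

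The function $v$ is periodic and Lipschitz in $x$, locally uniformly in $t$, and $\omega_\epsilon(s)/s\to\infty$ as $s\to0$. Hence, if \eqref{mod} fails, there is a first time $t>0$ at which the hypotheses of Lemma \ref{twopoint} hold with $r=r(t)$. Necessarily $\xi\le\Xi r$. Differentiating from the left in time and using \eqref{omega}, we get
$$
\pat v(x_1)-\pat v(x_2)\ge-\frac\nu r\,\xi\omega'(\xi)\ge-\frac\lambda4\frac{\omega(\xi)}\xi .
$$
On the other hand, \eqref{eqv}, \eqref{lot} and Lemma \ref{twopoint} give
$$
\pat v(x_1)-\pat v(x_2)\le-\frac\lambda2\frac{\omega(\xi)}\xi+C\xi\omega'(\xi)+C\le-\frac\lambda2\frac{\omega(\xi)}\xi+C_0 .
$$
By concavity, $\omega(\xi)/\xi\ge(a+b)/(\Xi r_0)$. This is a contradiction if $r_0<\lambda(a+b)/(4\Xi C_0)$, so \eqref{mod} holds. Both assertions follow, because $\omega_\epsilon(s)\le s^\epsilon$ and $r(t)\ge\max\{r_1,\min\{r_0,\nu t\}\}$.
\end{proof}

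The next lemma is a Schauder estimate, proved by the usual freezing of coefficients.

\begin{lem}\label{schauder}
Let $\beta=\epsilon/2$. Suppose that $\|v(t)\|_{C^\epsilon}\le H$ on $[t_0,t_1]\subset[0,T^*)$, with $t_1-t_0\le1$. Then $\|v(t)\|_{C^{1,\beta}}\le C(H)/(t-t_0)$ for $t_0<t\le t_1$.
\end{lem}
\begin{proof}
We shift time so that $t_0=0$, and we let constants depend on $H$. By \eqref{eqv} and the first form of $J$, the function $w=tv$ solves
$$
\pat w+A\Lambda w-W\pax w=\mathcal Tw+te+v,\qquad w(0)=0 .
$$
Here $A=\pi/(1+v^2)\ge c>0$, $W=V-\Re U$, and
$$
\mathcal Tw(x)=\int k(x,h)\frac{w(x+h)-w(x)}{h^2}\,dh,\qquad k(x,h)=\kappa(q,d)-\kappa(q,q).
$$

\textbf{Step 1 (the coefficients):} We have $|V|\le C$, because $|d-q|\le H|h|^\epsilon$ and $|d|\le2M/|h|$. Together with \eqref{drift} and \eqref{lot}, this shows that $A$, $W$ and $te+v$ are bounded in $C^\epsilon$. Next, $|k|\le C\min\{1,|h|^\epsilon\}$, and $k(\cdot,h)$ is bounded in $C^\epsilon$. Hence $|k|\le C|h|^\beta$, and $|k(x,h)-k(x',h)|\le C|h|^\beta z^\beta$ with $z=|x-x'|$. It follows that
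$$
|\mathcal Tw(x)-\mathcal Tw(x')|\le C\|w\|_{C^1}\int\big(z^\beta\min\{|h|,1\}+\min\{|h|,z\}\big)|h|^{\beta-2}dh\le C\|w\|_{C^1}z^\beta .
$$

\textbf{Step 2 (freezing):} Fix $x_0$, and write the equation as
$$
\pat w+A(x_0,t)\Lambda w-W(x_0,t)\pax w=G .
$$
Let $Q=1+\sup_{t\le t_1}\|w(t)\|_{C^{1,\beta/2}}$. By Step 1 and the bound $\|\Lambda w\|_{L^\infty}\le CQ$,
$$
|G(x,t)-G(x_0,t)|\le CQ|x-x_0|^\beta\qquad\text{for all }x .
$$
Let $P_r=e^{-r\Lambda}$ be the Poisson semigroup. Duhamel's formula gives
$$
\pax^2P_rw(x_0,t)=\int_0^t\big(\pax^2P_{\varrho(s)}G(\cdot,s)\big)(x_0+y(s))\,ds,
$$
where $\varrho(s)=r+\int_s^tA(x_0,s')\,ds'\ge r+c(t-s)$ and $y(s)=\int_s^tW(x_0,s')\,ds'$. Note that $|y(s)|\le C\varrho(s)$. The kernel of $\pax^2P_\varrho$ has integral zero and is bounded by $C(\varrho+|x|)^{-3}$. So the integrand is at most $CQ\varrho(s)^{\beta-2}$ in absolute value, and
$$
\|\pax^2P_rw(t)\|_{L^\infty}\le CQr^{\beta-1}\qquad\text{for all }r>0 .
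$$
For bounded $g$ one has $\|g\|_{C^\beta}\le C(\|g\|_{L^\infty}+\sup_rr^{1-\beta}\|\pax P_rg\|_{L^\infty})$; see \cite[Chapter V, \S4]{Stein}. Thus $X:=\sup_{t\le t_1}\|w(t)\|_{C^{1,\beta}}\le CQ$. Since $\|w\|_{L^\infty}\le C$, interpolation gives $X\le C+X/2$. As $X$ is finite, the lemma follows.
\end{proof}

\begin{prop}\label{global}
We have $T^*=\infty$. Moreover, $\|f(t)\|_{C^{2,\beta}}\le C(\delta)$ for $t\ge\delta>0$, and $\|\pat f(t)\|_{L^\infty}\le C(1+t^{-\epsilon})$.
\end{prop}
\begin{proof}
Lemmas \ref{holder} and \ref{schauder} give the $C^{2,\beta}$ bound on $[\delta,T^*)$. Hence $T^*=\infty$ by Proposition \ref{local}. Since $\frac{d-q}{1+d^2}=-q+O(1/|h|)$ for $|h|\ge1$, we have $|N[f]|\le C(1+\|v\|_{C^\epsilon})$. The last bound now follows from \eqref{split} and Lemma \ref{holder}.
\end{proof}

\section{Convergence of the approximate solutions}\label{sec4}
The notion of weak solution below is that of \cite{G}. When $f$ touches a wall, the arctangents in \eqref{strip} are extended by continuity.

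\begin{defi}\label{def}
Let $f\in C(\RR\times[0,\infty))\cap L^\infty([0,\infty),W^{1,\infty}(\RR))$. It is a \emph{weak solution} of \eqref{strip} if $|f|\le\pi/2$ and, for all $\varphi\in C_c^\infty(\RR\times[0,\infty))$,
$$
\int_0^\infty\!\!\int_\RR f\,\pat\varphi\,dx\,dt+\int_\RR f_0\,\varphi(x,0)\,dx=\int_0^\infty\!\!\int_\RR\Psi[f]\,\pax\varphi\,dx\,dt .
$$
It is a \emph{classical solution} of \eqref{plane} or \eqref{strip} if
$$
f\in C^1(\RR\times(0,\infty))\cap L^\infty_{loc}((0,\infty),W^{2,\infty}(\RR)),
$$
the equation holds pointwise for $t>0$, and $f(t)\to f_0$ uniformly as $t\to0$. In the strip we also require $\sup|f|<\pi/2$.
\end{defi}

\begin{prop}\label{exist}
The existence and regularity statements of Theorems \ref{main} and \ref{deep} hold. If $f_0\in C^{1,\gamma}$, and $\|f_0\|_{L^\infty}<\pi/2$ in the case of the strip, the solution can be chosen with $\sup_{t\ge0}\|v(t)\|_{C^\epsilon}<\infty$ for some $\epsilon>0$.
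\end{prop}
\begin{proof}
\textbf{Step 1 (the data):} Constants are stationary solutions, so we may assume that $-a\le\pax f_0\le b$ with $a,b>0$. In the strip we take $a=b=B_0$ in this step. Let $0\le\theta\le1$ be a smooth cutoff equal to $1$ near the origin. If $R_n\ge n$ is large enough, the slope of $(1-\frac1n)\theta(x/R_n)f_0(x)$ lies in $[-a,b]$. We mollify this function at scale $1/n$ and extend it periodically, with a period so large that the translates of its support are disjoint. The resulting functions $f_0^n$ converge to $f_0$ locally uniformly. They are bounded in $C^{1,\gamma}$ if $f_0\in C^{1,\gamma}$.

By Proposition \ref{global} the corresponding solutions $f^n$ are global. By Propositions \ref{local}--\ref{MPplane} they satisfy the bounds on amplitude and slope stated in the theorems.

\textbf{Step 2 (weak solutions in the strip):} For $\eta\neq0$, the integrand of $\Psi$ is a continuous function of $(f(x),f(x-\eta))\in[-\pi/2,\pi/2]^2$. It is bounded by $\pi$, and it equals $f(x)\sgn\eta+O(e^{-|\eta|})$ uniformly. Hence $|\Psi[f^n]|\le C$. Mollifying the equation $\pat f^n=\pax\Psi[f^n]$ at scale $r$, we get
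$$
|f^n(x,t)-f^n(x,s)|\le Cr+C|t-s|/r,
$$
and we choose $r=|t-s|^{1/2}$. By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly to some $f$, which satisfies \eqref{bounds}. By dominated convergence, $\Psi[f^n]\to\Psi[f]$ pointwise and boundedly. So $f$ is a weak solution.

\textbf{Step 3 (classical solutions):} In the plane, and in the strip when $\|f_0\|_{L^\infty}<\pi/2$, the estimates of Proposition \ref{global} are uniform in $n$. A subsequence then converges locally uniformly to a function $f$, and the convergence holds in $C_tC^2_x$ on compact subsets of $\RR\times(0,\infty)$. The limit obeys the same $C^{2,\beta}$ bounds, and $\|f(t)-f_0\|_{L^\infty}\le C(t+t^{1-\epsilon})$. By dominated convergence, $N[f^n]\to N[f]$ and $U[f^n]\to U[f]$, and the limits are continuous for $t>0$. Thus $f$ is a classical solution. For the last assertion we take $\epsilon=\min\{\epsilon_0,\gamma\}$ in Lemma \ref{holder}.
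\end{proof}

\section{Uniqueness}\label{sec5}
The next proposition completes the proof of Theorem \ref{main} and of the first part of Theorem \ref{deep}.

\begin{prop}
Let $f$ and $\tilde f$ be classical solutions with the same initial datum, and assume that $\sup_{t}\|\pax\tilde f(t)\|_{C^\epsilon}<\infty$ for some $\epsilon>0$. Then $f=\tilde f$.
\end{prop}
\begin{proof}
Let $u=f-\tilde f$. The formulas for $\pat f$ in Section \ref{sec2} only require $f(t)\in W^{2,\infty}$. Subtracting them and using \eqref{lot}, we obtain
$$
\pat u=(V[f]-\Re U[f])\,\pax u+\PV\int K\,\frac{u(x+h)-u(x)}{h^2}\,dh+O(\|u\|_{L^\infty}),
$$
where
$$
K=\frac{1+\tilde q^2-(d-\tilde q)(\tilde d-\tilde q)}{(1+d^2)(1+\tilde d^2)} .
$$
The kernel $K$ is bounded. Since $|\tilde d-\tilde q|\le C|h|^\epsilon$, it is nonnegative for $|h|\le h_0$, with $h_0>0$ independent of $t$. For $t\in[\delta,T]$ we also have $|V[f]|\le C_{\delta,T}$ and $|K-(1+q^2)^{-1}|\le C_{\delta,T}|h|$.

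For $\mu>0$ let $m(t)=\max_x\big(u(x,t)-\mu\sqrt{1+x^2}\big)$. At a maximum point,
$$
|\pax u|\le\mu,\qquad u(x+h)-u(x)\le h\,\pax u(x)+\mu h^2/2 .
$$
So the transport term and the integral over $|h|<h_0$ are at most $C_{\delta,T}\,\mu$. The integral over $|h|>h_0$ is at most $C\|u\|_{L^\infty}/h_0$. Thus the Lipschitz function $m$ satisfies
$$
m'\le C\|u\|_{L^\infty}+C_{\delta,T}\,\mu\qquad\text{a.e. on }[\delta,T],
$$
with $C$ independent of $\delta$. We integrate, let $\mu\to0$, and repeat the argument for $-u$. Gr\"onwall's inequality gives $\|u(t)\|_{L^\infty}\le e^{Ct}\|u(\delta)\|_{L^\infty}$, and we let $\delta\to0$.
\end{proof}

\begin{rem}\label{remuniq}
If both slopes are at most $1/\sqrt3$, the numerator $1-d\tilde d+\tilde q(d+\tilde d)$ of $K$ is nonnegative for all $h$. In that class the same proof gives uniqueness for merely Lipschitz data.
\end{rem}

\section{Optimality}\label{sec6}
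\begin{proof}[Proof of Theorem \ref{sharp}, part 1]
Let $B>\sqrt3$ and $\tau=1+iB$.

\textbf{Step 1 (a profile on the half-plane):} For a Lipschitz function $F\geq 0$ that equals $1+By$ near $y=0$, set
$$
I[F]=-\sum_\pm\int_\RR\Im\frac{\tau^2}{(y+i(\pm F(y)-1))^2}\,dy .
$$
Let $F_\infty(y)=|1+By|$. The integrand does not change when $F(y)$ is replaced by $-F(y)$. So we may compute $I[F_\infty]$ with $1+By$ in place of $F_\infty$. The first term is then zero, and the second is a multiple of $\int(\bar\tau y-2i)^{-2}dy=0$. Thus $I[F_\infty]=0$.

Let $F_n=F_\infty$ for $y\le n$, and $F_n=1+Bn+\sqrt3(y-n)$ for $y\ge n$. With $y=ns$, dominated convergence gives
$$
nI[F_n]=n\big(I[F_n]-I[F_\infty]\big)\longrightarrow\int_1^\infty\Big(\Gamma\Big(\sqrt3+\frac{B-\sqrt3}s\Big)-\Gamma(B)\Big)\frac{ds}{s^2},
$$
where $\Gamma(D)=4B(D^2-1)/(1+D^2)^2$. This function is strictly decreasing on $[\sqrt3,\infty)$, so the limit is positive. We fix $F=F_n$ with $I[F]>0$.

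\textbf{Step 2 (placing it near a wall):} Let $F^\delta$ be the mollification of $\min\{\max\{F,\delta\},\pi/(2\delta)\}$ by an even kernel at scale $\delta$, and put
$$
f_0(x)=-\frac\pi2+\delta F^\delta(x/\delta).
$$
Then $f_0\in C_c^\infty$, $-\pi/2<f_0\le0$ and $|\pax f_0|\le B$. For small $\delta$ we have $F^\delta=1+By$ on $|y|\le1/(2B)$. By \eqref{vt},
$$
\delta\,\pat v(0,0)=-4B\delta-\sum_\pm\int\Im\Big[\tau^2\delta^2S\big(\delta(y+i(\pm F^\delta(y)-1))\big)\Big]dy .
$$
We have $\delta^2S(\delta\zeta)=\zeta^{-2}+O(\delta^2)$ for bounded $\zeta$, and $|\delta^2S(\delta\zeta)|\le(\Re\zeta)^{-2}$ for all $\zeta$. Hence the right-hand side tends to $I[F]>0$ as $\delta\to0$. For small $\delta$ we get $v(0,0)=B$ and $\pat v(0,0)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}, part 2]
The mechanism is the one found by Zlato\v s \cite{Z2} on the half-plane: contact persists while the interface must flatten.

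We first check that the mean $\bar f$ is conserved. For $\eta=-h\ne0$, the integrand in \eqref{ft0}, summed over $j$, is the $x$-derivative of a periodic function. It equals $q\sgn\eta+O(e^{-|\eta|})$ at infinity. Near $\eta=0$ its first term is bounded. With $D=\pi/2-|f(x)|$ we have $|q|\le C\sqrt D$, because $f\in C^2$ and $|f|\le\pi/2$. So the second term is at most
$$
C\frac{(\sqrt D+|\eta|)|\eta|}{\eta^2+D^2}\le C|\eta|^{-1/2}.
$$
Conservation of $\bar f$ now follows from Fubini's theorem.

Since $f_0$ is not constant, $|\bar f|<\pi/2$. By Proposition \ref{local}, $\|f(t)\|_{L^\infty}=\pi/2$ for all $t<T^*$. If $P$ is the period, Proposition \ref{MPstrip} gives
$$
\frac\pi2-|\bar f|\le P\|\pax f(t)\|_{L^\infty}\le P\sqrt{\frac3{2t}} .
$$
Therefore $T^*\le\frac32P^2(\pi/2-|\bar f|)^{-2}$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{deep}]
Let $a>\LL(b)$, and let $s_*$ and $g_*$ correspond to $q=b$. Then $-a<s_*<0$. Put $h_1=(a+b)/(a+s_*)$, and define
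$$
F(h)=bh\ \text{ for }h\le1,\qquad F(h)=b-a(h-1)\ \text{ for }1\le h\le h_1,\qquad F(h)=s_*h\ \text{ for }h\ge h_1 .
$$
On $[1,h_1]$ we have $F(h)/h=-a+(a+b)/h$. Changing variables and using \eqref{balance}, we get
$$
\int_\RR g_b\Big(\frac{F(h)}h\Big)\frac{dh}{h^2}=\frac1{a+b}\Big(\int_{s_*}^bg_b+(a+s_*)g_*\Big)=\frac{g_*\,(a-\LL(b))}{a+b}>0 .
$$
We can approximate $F$ locally uniformly by functions $f_0\in C_c^\infty$ with $-a\le\pax f_0\le b$ and $f_0(h)=bh$ on $[-\frac12,\frac12]$. By Lemma \ref{lemplane} and dominated convergence, a close enough approximation has $v(0,0)=b$ and $\pat v(0,0)=J(0)>0$.
\end{proof}

\end{document}
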